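\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\Qb}{{\overline{\QQ}}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\fJ}{{\mathfrak J}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\bw}{{\mathbf w}}
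\newcommand{\bi}{{\mathbf i}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Universality of the Periods of Primitive Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove an analogue of the theorem of Belkale and Brosnan for the Feynman periods themselves. Every simple Hodge structure in the cohomology of a smooth projective variety over $\Qb$ is, up to a Tate twist, a subquotient of the minimal mixed Hodge structure of the period of a primitive log-divergent graph. The integrand is always $1/\Psi^2$, without numerators or regularization.

If Grothendieck's period conjecture holds, no class of motives that misses one such Hodge structure can account for all of these numbers. Our graphs have vertices of high degree, and the question remains open in $\phi^4$-theory.
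\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In the 1990s Broadhurst and Kreimer evaluated the periods of many primitive graphs and found multiple zeta values \cite{BK}. Kontsevich suggested that the reason should be visible over finite fields: the number of points of a graph hypersurface over $\FF_q$ should be a polynomial in $q$. Stembridge checked this up to 12 edges \cite{STEM}. Belkale and Brosnan then showed that the truth lies at the other extreme. After certain polynomials in $q$ are inverted, the point counts of graphs generate those of all varieties \cite{BB}. Explicit counter-examples with 14 edges were found by Schnetz \cite{FQ} and by Doryn \cite{DOR}, and a K3 surface appears at 16 edges \cite{FQ}, \cite{BS}.

These results do not tell us what the periods are. Bloch, Esnault and Kreimer attached a mixed Hodge structure $H_\Gamma$ to a primitive graph $\Gamma$ \cite{BEK}. The period depends only on a subquotient $H_\Gamma^{\min}$ which is cut out by the integrand and the domain of integration, and this subquotient may be small. In fact, \cite{FQ} contains counter-examples to Kontsevich's conjecture whose period is numerically a multiple zeta value. The closest result to ours is due to Brown and Doryn \cite{BD}. They showed for a graph with 16 edges that the integrand is not of Tate type. Their method follows the denominator reduction and reaches one distinguished piece of the cohomology. It remained possible that all periods live in a narrow world, for instance that of certain Calabi--Yau varieties. Brown's cosmic Galois theory \cite{BCG} works with a larger space of integrals, which have arbitrary numerators. Panzer and Schnetz point out that little is known about the position of the primitive periods in this space \cite{PS}.

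We show that there is no such narrow world (Thm.\ \ref{main}):
\begin{quote}
\emph{Let $Y$ be a smooth projective variety over $\Qb\subset\CC$ and let $M$ be a simple Hodge substructure of $H^*(Y,\QQ)$. Then a Tate twist of $M$ is a subquotient of $H_\Gamma^{\min}$ for some primitive graph $\Gamma$.}
\end{quote}
Every elliptic curve over $\Qb$ occurs in a Feynman period, and so does the cohomology of every variety of general type over $\Qb$. The theorem is unconditional. Its translation into a statement on real numbers (Cor.\ \ref{cormain}) needs the period conjecture.

The proof does not compute any period. We take points in $\RR^4$ and a system of triangles between them, and we fill each triangle with one of Schnetz's sequential graphs \cite{GF}. This gives infinitely many primitive graphs. Suppose that $M$ occurs in none of their periods. The sequential graphical functions are dense in a space of functions on the upper half plane. From this we deduce that $M$ is absent from the cohomology class of an explicit algebraic form $\omega$, even after twisting by polylogarithms (Prop.\ \ref{propA}). A second density argument, now with single-valued polylogarithms, allows us to multiply $\omega$ by arbitrary Laurent polynomials in the shapes of the triangles (Thm.\ \ref{thmB}). Finally, we choose the triangles such that these multiples of $\omega$ have residues along $Y$ (Prop.\ \ref{propgeo}). This is a contradiction.

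Besides the graphical functions we use Brown's single-valued polylogarithms \cite{BSV} and a pairing of holomorphic with antiholomorphic forms in the spirit of \cite{BDU}. The last step is a von Staudt construction, as in Mn\"ev's theorem and in \cite{BB}.

The theorem concerns pure constituents. It says nothing about extensions, it gives no bound on the size of $\Gamma$, and $\Gamma$ is not a $\phi^4$-graph. We return to the last point in Sect.\ \ref{outlook}.

\section{The Universality Theorem}
\subsection{Basic Definitions and Rules}

A connected graph $\Gamma$ with $n$ edges and $h_1$ loops is primitive if $n=2h_1$ and every non-empty proper subgraph has more than twice as many edges as loops. For $n=2h_1$ this is equivalent to the convergence of the period \cite[Prop.\ 5.2]{BEK}
\begin{equation}\label{period}
P_\Gamma=\int_0^\infty\!\!\cdots\!\int_0^\infty\frac{ds_1\cdots ds_{n-1}}{\Psi_\Gamma^2|_{s_n=1}},\qquad
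\Psi_\Gamma=\sum_{T\ \rm span.\ tree}\ \prod_{e\notin T}s_e .
\end{equation}
The integrand and the domain define a vector $\omega_\Gamma$ and a covector $\sigma_\Gamma$ of $H_\Gamma$. Take the smallest substructure of $H_\Gamma$ whose complexification contains $\omega_\Gamma$, and divide it by its largest substructure on which $\sigma_\Gamma$ vanishes. The result is $H_\Gamma^{\min}$ (see \cite{BN}).

Mixed Hodge structures are rational and graded-polarizable. We use Saito's theory \cite{SAI} in the following form. Cohomology with coefficients in an admissible variation carries a mixed Hodge structure. It is compatible with pull-backs, direct images, nearby cycles and residues. The Hodge filtration comes from the logarithmic de Rham complex and is strict.

Let $G_1$ be the subgroup of the Tannaka group of mixed Hodge structures that acts trivially on all mixed Tate structures. Let $\fA$ be the algebra of natural endomorphisms $\xi$ of the functor $H\mapsto H_\CC$ with
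\begin{equation}\label{tatelin}
\xi_{H\otimes T}=\xi_H\otimes1\quad\hbox{for all mixed Tate }T.
\end{equation}
This is the completed group algebra of $G_1$. On a given $H$ each $\xi$ acts as a linear combination of elements of $G_1(\CC)$.

We fix a simple Hodge structure $M$ which is not Tate. We call $H$ \emph{$M$-free} if no Tate twist of $M$ is a subquotient of $H$. Let $\fJ\subset\fA$ be the ideal of operators that vanish on all $M$-free structures. Deligne's splitting $H_\CC=\bigoplus I^{p,q}\cong{\rm gr}^WH_\CC$ is natural and respects tensor products. The projector $e_M$ onto the Tate twists of $M$ in ${\rm gr}^WH$ therefore lies in $\fJ$, and it vanishes only on $M$-free structures. We call $\xi$ \emph{homogeneous} if it shifts the index $p$ by a fixed amount. It is \emph{antihomogeneous} if it does so for the complex conjugate splitting. Every $\xi\in\fJ$ is a sum of homogeneous elements of $\fJ$, and also a sum of antihomogeneous ones. Both sums are finite on each $H$.

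Next we introduce polylogarithmic coefficients. Put $C=\PP^1\setminus\{0,1,\infty\}$ and
\[
\omega_0=\frac{dt}{t},\qquad\omega_1=\frac{dt}{t-1},\qquad\omega_2=\omega_0-\omega_1 .
\]
Each of these three forms is regular at exactly one puncture. Let $U=\CC\langle e_0,e_1\rangle$ be the free algebra, $I$ its augmentation ideal and $\hat U$ its completion. With $A=\omega_0e_0+\omega_1e_1$, every finite dimensional nilpotent left $U$-module $P$ defines a connection $d+A$ on $C$. We denote its local system by $P$, too. For $P=U/I^r$ this is the admissible mixed Tate variation of paths with base point $1/2$ \cite{HZ}. Its filtration $F^{-p}$ is spanned by the words of length $\leq p$. The fiber $U/I^r$ at the base point acts on it from the right by a morphism of variations.

Let $K(t)\in\hat U$ solve $dK=KA$, $K(1/2)=1$. A \emph{polylogarithm} is a function $f=\phi(K)$, where $\phi$ is a linear form on some $U/I^r$. We put $\partial_uf=\phi(Ku)$ for $u\in U$, so that $df=\omega_0\partial_{e_0}f+\omega_1\partial_{e_1}f$. The coefficients of $K$ are linearly independent over the rational functions. With several variables $t_j$ we use the tensor product of one copy of $U$ per variable, and we keep the notation.

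For a finite or infinite word $w=a_1a_2\ldots$ in the letters $0,1,2$ let $P_w$ be the module with basis $p_0,p_1,\ldots$ and
\begin{equation}\label{Pw}
Ap_i=\omega_{a_{i+1}}p_{i+1}.
\end{equation}
If $w$ has finite length $N$, we set $Ap_N=0$. We also need the module $E_w$ which obeys Eq.\ (\ref{Pw}) for $i<N$ and in which $p_N$ generates a free module. Let $J_w\subset U$ be the annihilator of $p_0\in E_w$.

On an affine variety the top cohomology is right exact, so
$H^d(P)=H^d(U/I^r)\otimes_UP$ for large $r$. By Eq.\ (\ref{tatelin}) every $\xi\in\fA$ is $U$-linear. Hence $\xi$ acts on $H^d(P)$, although $P$ carries no Hodge structure in general. For the modules $P_w$ and $E_w$ we identify $p_0$ with the image of $1\in U$.

Let $Z$ be smooth and affine of dimension $d$. Let $B\subset Z$ be a normal crossing divisor, $t_j:Z\setminus B\to C$ morphisms and $\sV$ an admissible variation on $Z\setminus B$. We only need the cases $\sV=\QQ$ and $d=1$, $B=\emptyset$. Choose a compactification $\bar Z$ on which $B$ and the boundary $B_\infty$ have normal crossings and the $t_j$ extend to maps to $\PP^1$. With Deligne's extension of $\sV$ we put, for any $U$-module $P$,
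\[
\sK(P)=R\Gamma\big(\bar Z,\Omega^\bullet(\log(B+B_\infty))(-B)\otimes\sV\otimes P\big).
\]
We write $H^i(Z,B;\,\cdot\,)$ for the cohomology of the extension by zero across $B$.

\begin{lem}\label{lempol}
The group $H^i\sK(U)$ is the direct sum of the graded pieces, with respect to the index $p$, of $\varprojlim_rH^i(Z,B;\sV\otimes U/I^r)$. It vanishes for $i>d$ and it is stable under all homogeneous $\xi$. Moreover, $H^d\sK(P)=H^d\sK(U)\otimes_UP$.
\end{lem}
\begin{proof}
Only words of bounded length enter $F^{-p}\sK(U)$. This complex therefore equals $F^{-p}\sK(U/I^r)$ for large $r$. By strictness its cohomology is $F^{-p}H^i(Z,B;\sV\otimes U/I^r)$. We take the union over $p$. The vanishing holds because $Z$ is affine. The last claim follows because $\sK(U)$ is a bounded complex of flat modules without cohomology above degree $d$.
\end{proof}

We have to know that the usual manipulations of integrals are compatible with $\fA$. By an \emph{integral} we mean a finite linear combination of terms $\int_\sigma\alpha f$. Here $\sigma$ is an oriented open semi-algebraic set of real points of a $d$-dimensional variety, $\alpha$ is a rational $d$-form which is absolutely integrable on $\sigma$, and $f$ is a continuous branch of a polylogarithm in rational functions $t_j$. Algebraic functions are allowed, as we may pass to a cover. Note that each single term has to converge.

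Resolve singularities over $\RR$ such that the boundary of $\sigma$, the divisor of $\alpha$ and the loci $t_j\in\{0,1,\infty\}$ have simple normal crossings. Then $\sigma$ is locally a union of orthants. By integrability no polar component of $\alpha$ meets the closure of $\sigma$ (compare \cite{BB2}). In particular, $\alpha$ remains integrable after multiplication by logarithms. We remove the polar components and an ample divisor without real points. This leaves an affine \emph{model} $(Z,B)$ on which $\alpha$ is regular and $\sigma$ has compact closure. The pair $(\sigma,f)$ is a covector of $H=H^d(Z,B;U/I^r)$. We define $\per_\xi\int_\sigma\alpha f$ as its value on $\xi[\alpha\otimes1]$. Explicitly,
\begin{equation}\label{perxi}
\per_\xi\int_\sigma\alpha f=\sum_u\int_\sigma\alpha_u\,\partial_uf\qquad\hbox{if}\qquad\xi[\alpha\otimes1]=\Big[\sum_u\alpha_u\otimes u\Big].
\end{equation}
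Any two models are dominated by a third. So $\per_\xi$ is well defined, additive, and invariant under algebraic changes of variables. By the same comparison with the blow-up of \cite{BEK}, $\per_\xi P_\Gamma=\sigma_\Gamma(\xi\omega_\Gamma)$. This number can be computed in $H_\Gamma^{\min}$. It vanishes for all $\xi\in\fJ$ if $H_\Gamma^{\min}$ is $M$-free.

We call an integral \emph{null} if $\per_\xi$ vanishes on it for all $\xi\in\fA$. Two integrals are \emph{equivalent} if their difference is null. An integral is \emph{Tate} if it is equivalent to its value, considered as a zero-dimensional integral. Integrals over a point or over an interval of $\PP^1$ are Tate, because $H$ is mixed Tate in these cases.

\begin{lem}\label{lemfub}
Consider an integral and a semi-algebraic map $x$ on its domain.
\begin{enumerate}
\item Let $x$ take values in $(0,1]$. If the part over $(c,1]$ is Tate for every $c>0$, then the integral is Tate.
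\item Let $x$ take values in $\RR^k$. If the integrals over almost all fibers of $x$ are null, then the integral is null.
\end{enumerate}
\end{lem}
\begin{proof}
By induction we may assume $k=1$. We cut the range of $x$ into intervals and choose a model on which $x$ is a morphism to $\PP^1$. We may then assume that $\sigma$ lies over $(a,b)$, that $B$ contains the fibers $Z_a$ and $Z_b$, and that the groups $H_c=H^d(Z,B\cup Z_c;U/I^r)$ form an admissible variation on a curve containing $(a,b)$. For a linear combination we take direct sums. The variation has the algebraic section $s(c)=[\alpha\otimes1]$. The parts of $\sigma$ to the left and to the right of $c$ give flat covectors $\sigma_-$ and $\sigma_+$. Their sum factors through the constant quotient $H$.

After a finite base change the algebraic monodromy group $\Pi$ is connected. An element $g\in G_1$ acts on every $H_c$ and on the limit structures at $a$ and $b$. We transport these actions to one fiber and call them $g_c$, $g_a$, $g_b$. The theorem of the fixed part has two consequences \cite{AND}, \cite{DE}. First, $g_c$, $g_a$, $g_b$ agree modulo $\Pi$. Second, they lie in the subgroup $\sG$ of the generic Mumford--Tate group that acts trivially on the mixed Tate representations, and $\sG$ is the image of $G_1$ for very general $c$.

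We claim that
\begin{equation}\label{limit}
\sigma_-(g_as(c))\to0\quad\hbox{for }c\to a,
\end{equation}
and likewise at $b$. Restriction to a neighborhood of $Z_a$ is a morphism of mixed Hodge structures from the limit of $H_c$ to the cohomology in degree $d-1$ of $Z_a$ with coefficients in the nearby cycles. The image of its dual consists of the chains that shrink onto a compact subset of $Z_a$. This image contains $\sigma_-$ and it is stable under $g_a$. The integral of a regular form with logarithmic coefficients over such a chain tends to zero. This proves Eq.\ (\ref{limit}).

In case (1) we have $\sigma_+((h-1)s(c))=0$ for $h\in\sG$ and very general $c$, hence for all $c$. So $\per_g-\per_1$ takes the value $\sigma_-((g_a-1)s(c))$ on the integral. This is zero by Eq.\ (\ref{limit}).

In case (2) the derivative of $s(c)$ is the image of the class of the fiber integrand. Therefore $\sigma_\pm(hs(c))$ is constant in $c$ for every $h\in\sG$. By Eq.\ (\ref{limit}) the functions $\sigma_-(g_as)$ and $\sigma_+(g_bs)$ vanish. By analytic continuation $\sigma_+(g_b\pi s)=0$ for all $\pi\in\Pi$. Thus $\sigma_+(g_as)=0$, and $\per_g$ vanishes.
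\end{proof}
We use (2) as follows: two integrals over the same base are equivalent if their fiber integrals are Tate and have equal values. In other words, Tate fibers may be integrated out.

We turn to graphs. For points in $\RR^4$ put $d_{ab}=(x_a-x_b)^2$. A triangle $(x_a,x_b,x_c)$ has a \emph{shape} $z$ in the upper half plane $\HH$. With $y=\bar z$ it is given by
\begin{equation}\label{shape}
zy=d_{ac}/d_{ab},\qquad(1-z)(1-y)=d_{bc}/d_{ab}.
\end{equation}
We attach the letters $0,1,2$ to the corners $a,b,c$. Up to sign, $\omega_i$ is then the logarithmic differential of the ratio of the two sides at the corner $i$. Permutations of the corners act on $\HH$ by conformal or anticonformal maps which permute the densities $|\omega_i|^2$ accordingly.

For a finite word $w$ we define a graph $\gamma_w$ with three external corners. The graph $\gamma_\emptyset$ is the three-star. To obtain $\gamma_{iw}$ we choose a corner of $\gamma_w$ other than $i$, make it internal, and join it to the corner $i$ and to a new corner that takes its place. Each step adds one vertex and two edges. The Feynman integral of $\gamma_w$ is the integral of $\prod_e1/d_e$ over the internal vertices.

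Let $F_\emptyset=D$ be the Bloch--Wigner dilogarithm. Let $A_a$ be the operator that solves $-\partial_z\partial_{\bar z}A_aF=|\omega_a|^2F$ on $\HH$ with zero boundary values, and put $F_{aw}=A_aF_w$. These are Schnetz's sequential functions \cite{GF}. They are single-valued polylogarithms in $z$ and $\bar z$. Indeed, single-valued primitives exist \cite{BSV}, and the part of a single-valued solution that is odd under $z\leftrightarrow\bar z$ has zero boundary values. At $0$ they have expansions in $z$, $\bar z$ and $\log|z|$ that are divisible by $z-\bar z$, and similarly at $1$ and $\infty$. Hence, for some $N$,
\begin{equation}\label{bound}
|F_w|\lesssim\delta\lambda^N,\qquad\delta=\frac{\im z}{1+|z|^2},\qquad\lambda=1+\big|\log|z|\big|+\big|\log|1-z|\big|.
\end{equation}

\begin{lem}\label{lemgf}
The Feynman integral of $\gamma_w$ is Tate. Its value is a positive constant times $F_w(z)/\Area$, where $\Area$ is the area of the triangle.
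\end{lem}
The formula for the value is due to Schnetz \cite{GF}.
\begin{proof}
We use induction. By symmetry we may assume that the step from $\gamma_w$ to $\gamma_{iw}$ replaces the corner $c$. By Lemma \ref{lemfub} (2) we may insert $F_w/\Area$ for $\gamma_w$; the remaining integral over $x'\in\RR^4$ converges term by term. Let $z'$ be the shape of $(x_a,x_b,x')$. Integration over the two-sphere on which $z'$ is constant gives, up to a constant,
\[
\frac{1}{\Area}\int_\HH\log\Big|\frac{z-\bar z'}{z-z'}\Big|^2\,|\omega_i(z')|^2F_w(z')\,d^2z' .
\]
The logarithm is the Green function of $\HH$, which proves the formula. By Lemma \ref{lemfub} (1) we may remove small squares around $z'=0,1,z$ and the outside of a large square. On the rest all terms converge. The integration over the sphere is Tate. Green's formula for $F_{iw}$ then reduces the integral to line segments, by horizontal and vertical integrations. So it is Tate. The star is treated in the same way, with $\im z'/|1-z'|^2$ in place of $F_w$ and $i=0$.
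\end{proof}

For a word $w=a_1\ldots a_k$ and a function $F$ we put $D_a=\partial_z/\omega_a$, where $\omega_a$ stands for the coefficient of $dt$, and
\[
F^{(i,j)}=D_{a_i}\cdots D_{a_1}\bar D_{a_j}\cdots\bar D_{a_1}F,\qquad0\leq i,j\leq k.
\]
Let $\sF_w$ be the space of those linear combinations of the functions $F_{wv}$ (with arbitrary words $v$) that are killed by $J_w$ in both variables $z$ and $y$. For $F\in\sF_w$ and monomials $u,u'$ of lengths $i,j\leq k$ we have $\partial_{u\otimes u'}F=cc'F^{(i,j)}$, where $up_0=cp_i$ and $u'p_0=c'p_j$.

\begin{lem}\label{lemdense}
For every $f\in C_c^\infty(\HH)$ there is a sequence $F_\nu\in\sF_w$ such that $\lambda^{-k}(F_\nu-f)^{(i,j)}\to0$ uniformly on $\HH$ for all $i,j\leq k$.
\end{lem}
\begin{proof}
Let $\sH$ be the completion of $C_c^\infty(\HH)$ in the Dirichlet norm. Up to a constant, $\langle A_aF,G\rangle=\int|\omega_a|^2F\bar G$. In a logarithmic coordinate $\HH$ is a strip and $|\omega_a|^2$ is the Lebesgue measure. By Poincar\'e's inequality $A_a$ is bounded and self-adjoint on $\sH$.

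The orthogonal projection $\pi$ onto the closed span of all $F_v$ commutes with the $A_a$. It therefore extends to an orthogonal projection of $L^2(\HH,\mu)$, where $\mu=\sum_a|\omega_a|^2$. There it commutes with the multiplications by $|\omega_a|^2/\mu$. These functions determine $|z|$ and $|1-z|$, so they separate the points of $\HH$. Thus $\pi$ is the multiplication by an indicator function. We have $\pi D=D$ and $D>0$, hence $\pi=1$. So the $F_v$ span a dense subspace of $\sH$.

For $G\in\sH$ let $F=A_{a_1}\cdots A_{a_k}A_0G$, extended to $C(\CC)$ as an odd function. The metric $\mu$ has cylindrical ends. By elliptic regularity all derivatives of $F$ of order $\leq2k$ are $\lesssim\|G\|$ in this metric. Therefore $|F^{(i,j)}|\lesssim\|G\|\varrho^{-2k}$, where $\varrho$ is the spherical distance to the punctures. Moreover, $F^{(i,i)}=\pm A_{a_{i+1}}\cdots A_0G$ satisfies $|F^{(i,i)}|\lesssim\|G\|$. For $i>j$ we have
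\begin{equation}\label{chain}
\bar D_{a_i}\cdots\bar D_{a_{j+1}}F^{(i,j)}=F^{(i,i)},
\end{equation}
and the case $i<j$ is conjugate. If $|g|\leq\lambda^N$, the Cauchy transform, normalized at a fixed point, solves $\bar D_ah=g$ with $|h|\lesssim\lambda^{N+1}$. So Eq.\ (\ref{chain}) has a solution that is linear in $G$ and $\lesssim\|G\|\lambda^k$. It differs from $F^{(i,j)}$ by a solution of the homogeneous equation of growth $O(\varrho^{-2k})$. These solutions form a finite dimensional space, and the difference depends continuously on $G$. Hence the conditions $F^{(i,j)}=O(\lambda^k)$ define a closed subspace $\sH'\subset\sH$ of finite codimension, and on $\sH'$ we have $|F^{(i,j)}|\lesssim\|G\|\lambda^k$.

The function $F=f$ comes from some $G\in C_c^\infty(\HH)$, and $G\in\sH'$. As the codimension is finite, $G$ is a limit of linear combinations $G_\nu\in\sH'$ of the $F_v$. The corresponding $F_\nu$ converge as claimed.

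It remains to see that $J_w$ kills $F_\nu$. A solution of $\bar D_ah=g$ of logarithmic growth is unique up to a constant. It is a single-valued polylogarithm if $g$ is one. By Eq.\ (\ref{chain}) all $F_\nu^{(i,j)}$ are polylogarithms. We compare $\partial_zF_\nu^{(i,j)}=\omega_{a_{i+1}}F_\nu^{(i+1,j)}$ with the formula for the differential of a polylogarithm. By linear independence the $\partial_uF_\nu$ obey Eq.\ (\ref{Pw}) in $z$, and likewise in $y$.
\end{proof}

\subsection{Methods}

Consider vertices $0,\ldots,V-1$ with $V\geq5$, and $m=2V-2$ distinct triangles $\tau$ on them. Let $X_0$ be a birational model of the quotient of $(\CC^4)^V$ by translations, scalings and $SO(4)$. Its dimension is $d=4V-11$. Let $X\to X_0$ be the cover on which the solutions $z_\tau,y_\tau$ of Eq.\ (\ref{shape}) are rational functions. It is irreducible, because the discriminants of distinct triangles are distinct irreducible polynomials. We denote these $2m$ functions by $t_j$. Let $\sigma\subset X$ be the set of real configurations with $z_\tau\in\HH$ whose first five points are positively oriented. We make two assumptions.
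\begin{enumerate}
\item[(T1)] Any $s$ triangles, $0<s<m$, have at least $(s+3)/2$ vertices.
\item[(T2)] A generic point of $\sigma$ is the only point of $\sigma$ with its shapes.
\end{enumerate}
For words $\bw=(w_\tau)$ let $\Gamma_\bw$ be the graph obtained by gluing $\gamma_{w_\tau}$ into each triangle. The sides of the triangles are not edges. We put $x_0=0$, fix a unit vector $x_1$ and integrate $d^4x_2\cdots d^4x_{V-1}/\prod_\tau\Area_\tau$ over the orbits of $SO(3)$. Up to a constant this gives a rational $d$-form $\omega\neq0$ on $X$. Both $X$ and $\omega$ are defined over $\Qb$.

\begin{prop}\label{propA}
The graphs $\Gamma_\bw$ are primitive. Suppose that $\per_\xi P_{\Gamma_\bw}=0$ for all $\bw$ and all $\xi\in\fJ$. Then there are a word $w_0$ and a dense affine open $X^\circ\subset X$ over $\Qb$ such that
\[
\xi[\omega\otimes1]=0\quad\hbox{in}\quad H^d\Big(X^\circ,\bigotimes_\tau z_\tau^*P_{w_\tau}\otimes y_\tau^*P_{w_\tau}\Big)
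\]
for all $\xi\in\fJ$ and all finite words $w_\tau$ that begin with $w_0$.
\end{prop}
\begin{proof}
\emph{Step 1: position space.} Let $\Gamma$ have $v$ vertices and $n=2v-2$ edges. Integrate $(\sum_es_ed_e)^{-n}$ over $s_e>0$ with $s_n=1$, and over the positions of all vertices other than $x_0,x_1$. The $s$-integrations are rational and give a constant times $\prod_e1/d_e$. After a linear substitution the $x$-integral is elementary in polar coordinates. It gives a constant times the inverse square of the dual graph polynomial, which yields Eq.\ (\ref{period}) under $s_e\mapsto1/s_e$. Both kinds of fibers are Tate. By Lemma \ref{lemfub} the period is equivalent to a constant multiple of the position space integral.

Every $\Gamma_\bw$ has $n=2v-2$. Let all words be empty. We need that a connected proper subgraph with $v'\geq2$ vertices has at most $2v'-3$ edges. Centers of incomplete stars have degree $\leq2$ and may be removed, and for unions of stars the bound is (T1). So this graph is primitive. The integral of a star is $\gtrsim L^{-2}$, where $L$ is the longest side, and $\delta/\Area\asymp L^{-2}$. Hence
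\begin{equation}\label{conv}
\omega\prod_\tau\delta(z_\tau)\quad\hbox{is absolutely integrable on }\sigma.
\end{equation}
By Eq.\ (\ref{bound}) and Lemma \ref{lemgf} all $P_{\Gamma_\bw}$ converge, so all $\Gamma_\bw$ are primitive.

\emph{Step 2: the boundary of $\HH$.} The form $\omega$ itself need not be integrable. We have to make the vanishing of $F$ on the boundary explicit. Take a small rational $\epsilon>0$ and the strip $|\re z|<2/3$, $0<\im z<\epsilon$. The complement $K_0\subset\HH$ of its six images under permutations of the corners is compact. We choose $\epsilon$ such that some point of $\sigma$ has all shapes in the interior of $K_0$.

Let $F\in\sF_w$, where $w$ begins with $012$. For $z$ in the strip put $\zeta_0=\re z+is_0\im z$ and $\Theta=z\partial_z+y\partial_y$. Then
\begin{align*}
F(z)&=i\im z\int_0^1(\partial_zF-\partial_yF)(\zeta_0)\,ds_0,\\
\partial_zF(\zeta_0)&=\frac1{\zeta_0}\int_{0<s_1<\cdots<s_4<1}(\Theta^4z\partial_zF)(s_1\zeta_0)\,\frac{ds_1}{s_1}\cdots\frac{ds_4}{s_4},
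\end{align*}
and similarly for $\partial_yF$. We have $\Theta^4z\partial_zF=\sum_{|u|\leq5}r_u\partial_uF$ with rational functions $r_u$ that are regular on the closed strip. Every monomial with $r_u(0,0)\neq0$ is a product of five letters $e_0$. One of the two variables carries at least three of them. Such a monomial kills $F$, because one of the first three letters of $w$ is regular at $0$. After dropping these terms we obtain
\begin{equation}\label{kernel}
F(z)=\sum_{|u|\leq5}\int\kappa_u(z,s)\,\partial_uF(\zeta)\,ds,\qquad\sum_u\int|\kappa_u|\,ds\lesssim\delta(z).
\end{equation}
The kernels $\kappa_u$ are rational and independent of $F$, and $\zeta=s_1\zeta_0$ lies in the strip. The right hand side is Tate, as we see by integrating $s_4,s_3,s_2,s_1,s_0$ in this order. There are analogous formulas on the images of the strip. On $K_0$ we leave $F$ as it is and put $\zeta=z$.

Let $F_\tau\in\sF_{w_\tau}$. By Lemmas \ref{lemfub} and \ref{lemgf} the corresponding linear combination of periods is equivalent to a finite sum
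\begin{equation}\label{pieces}
\sum_S\sum_u\int_{\sigma_S}\alpha_{S,u}\;\partial_u\prod_\tau F_\tau(\zeta_\tau).
\end{equation}
All terms converge by Eqs.\ (\ref{conv}) and (\ref{kernel}). The domains and forms do not depend on the $F_\tau$. One piece $S$ is the integral of $\omega\prod F_\tau(z_\tau)$ over the part of $\sigma$ with all $z_\tau\in K_0$. In every other piece some $\zeta_\tau$ stays outside of $K_0$. We fix a model $(Z_S,B_S)$ over $\Qb$ for each piece and put $v_S=[\sum_u\alpha_{S,u}\otimes u]$.

\emph{Step 3: polynomial classes.} Let $P_\infty$ be the tensor product of $2m$ copies of $P_w$, for the infinite word $w=012012\ldots$. On $P_w$ the residue of $A$ at each puncture has cube zero. So the residues of the connection along $B_\infty$ are nilpotent on $P_\infty$. In this situation the logarithmic complex $\sK(P_\infty)$ is quasi-isomorphic to the complex with arbitrary poles along $B_\infty$, because the quotients of the filtration by the pole order are acyclic \cite[II.3.13]{DEL}. Hence $v_S$ is cohomologous to a logarithmic cocycle.

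Only finitely many $p_i$ occur in this relation. It therefore holds with coefficients in $E_{w_0}^{\otimes2m}$, where $w_0$ is a sufficiently long initial part of $012012\ldots$. By Lemma \ref{lempol}, $v_S$ is congruent modulo the ideals $J_{w_0}$ to an element of $H^d\sK(U)$. If $\xi\in\fJ$ is homogeneous, we obtain modulo these ideals
\begin{equation}\label{xiv}
\xi v_S=\Big[\sum_{|u|\leq k}\beta_{S,u}\otimes u\Big]
\end{equation}
for some $k\geq|w_0|$. The forms $\beta_{S,u}$ are regular on $Z_S$, and Eq.\ (\ref{xiv}) holds for all truncations $U/I^r$ at once.

\emph{Step 4: density.} It suffices to treat homogeneous $\xi$ and words $w_\tau$ of a common length $k$, which may be taken as large as we like. We apply $\per_\xi$ to Eq.\ (\ref{pieces}). By our assumption and Eq.\ (\ref{perxi}),
\[
\sum_S\sum_{\bi}\int_{\sigma_S}\beta_{S,\bi}\prod_\tau F_\tau^{(i_\tau,j_\tau)}(\zeta_\tau)=0\qquad\hbox{for all }F_\tau\in\sF_{w_\tau}.
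\]
Here $\bi=(i_\tau,j_\tau)_\tau$, and $\sum\beta_{S,\bi}\otimes p_\bi$ is the image of the form in Eq.\ (\ref{xiv}). The $\beta_{S,\bi}$ are integrable against powers of logarithms. By Lemma \ref{lemdense} the identity extends to $F_\tau\in C_c^\infty(\HH)$. If the supports lie in the interior of $K_0$, only the first piece contributes. We drop its index $S$ and obtain
\begin{equation}\label{distr}
\sum_\bi\int_\sigma\beta_\bi\,f^{(\bi)}=0
\end{equation}
for all smooth $f$ with compact support in the interior of $K_0^m$.

\emph{Step 5: exactness.} By (T2), $d$ of the $t_j$ are \'etale coordinates on a dense affine open $X^\circ$ of the first model. We may assume that $X^\circ$ does not meet the divisor $B$ of this model. Extend the $w_\tau$ to infinite words. Modulo exact forms we can use Eq.\ (\ref{Pw}) to lower the indices that belong to these $d$ coordinates. So we may assume that $\sum\beta_\bi\otimes p_\bi$ involves only the indices of the other $2m-d$ variables. This amounts to integration by parts and preserves Eq.\ (\ref{distr}).

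By (T2) there is an open set in $K_0^m$ whose preimage in $\sigma$ is non-empty, lies in $X^\circ$ and is embedded as a submanifold. The remaining derivatives are taken in directions that complement its complexified tangent space. Therefore the restrictions of the $f^{(\bi)}$ can be prescribed independently. All $\beta_\bi$ vanish on this part of $\sigma$, which is Zariski dense. So they are zero.
\end{proof}

Our second method works on a curve. Let $S\subset C$ be Zariski open and dense. Local systems on $S$ are complex and have quasi-unipotent local monodromy. We put
\[
\bH(\sV)=H^1(S,\sV\otimes\hat U)=\varprojlim_rH^1(S,\sV\otimes U/I^r).
\]
This is a right $\hat U$-module. An algebraic one-form $\rho$ with values in $\sV$ has a class $[\rho]=[\rho\otimes1]$ in it. We will use the following remark several times. If a complete module $P$ has no non-zero submodule of finite dimension, then $H^0(S,\sV\otimes P)=0$ for all $\sV$. So $H^1(S,\,\cdot\otimes P)$ is exact. This applies to $\hat U$, to the completions $\hat E_w$ and $\hat P_w$ ($w$ infinite in the latter case), and to $\hat U/\hat Ue$ if $e$ is one of two free generators.

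Complex conjugation with respect to the rational structure of $\hat U$ maps $e_i$ to new free generators $\bar e_i\equiv-e_i\bmod I^2$. They generate a polynomial algebra $\bar U\subset\hat U$, and we write $I$ for its augmentation ideal, too. The conjugate of $\sK(U)$ is a complex $\bar\sK(\sV)$ of antiholomorphic logarithmic forms with coefficients in $\bar U$ and connection form $\bar A$. It is defined for every $\sV$ and exact in $\sV$. Let $Q(\sV)$ be its first cohomology, a right $\bar U$-module. The transition from the holomorphic to the antiholomorphic frame is
\begin{equation}\label{sv}
\sL=\bar K^{-1}K,\qquad\bar\partial\sL=-\bar A\sL .
\end{equation}
Its coefficients span the algebra of single-valued polylogarithms \cite{BSV}. This algebra contains $\log|t|$, $\log|1-t|$ and $D$.

\begin{lem}\label{lemQ}
Let $\sV$ be a subquotient of the local system of an admissible variation, and let $Q=Q(\sV)$.
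\begin{enumerate}
\item $Q$ is the only cohomology of $\bar\sK(\sV)$. It is finitely generated, $QI^j$ is free for some $j$, and $Q$ is a submodule of its completion $\bH(\sV)$.
\item Multiplication by $\bar e_0$, $\bar e_1$ or $\bar e_0+\bar e_1$ is injective on $Q$.
\item Let $v$ be a finite word. An element of $H^1(S,\sV\otimes\hat E_v)$ is zero if it vanishes in $H^1(S,\sV\otimes P_w)$ for all finite words $w$ that begin with $v$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\sV$ be a variation. By Lemma \ref{lempol} and the remark above, $Q$ is the only cohomology, and it is graded. It is finitely presented because the complex is perfect. Submodules of free $\bar U$-modules are free \cite{COHN}. So $Q$ has a graded free resolution of length one, and its part of high degree is free. Hence $QI^j$ is free for large $j$. These properties pass to direct summands. They also pass to extensions, because a free quotient splits off. By Deligne's semisimplicity theorem every simple constituent of our $\sV$ is a direct summand of a pure variation. Finally, $Q/QI^r=H^1(S,\sV\otimes U/I^r)$ by right exactness, and $\bigcap QI^r=0$ by freeness.

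(2) The kernel of $e$ on $\bH(\sV)$ is $H^0(S,\sV\otimes\hat U/\hat Ue)=0$.

(3) By exactness of the functors for $\hat E_v$ and $\hat P_w$ we may assume that $\sV$ is simple. If $\sV$ is not constant, then $H^0(S,\sV\otimes P)=0$ for all nilpotent $P$, so $H^1(S,\sV\otimes\cdot\,)$ preserves injections. Each $E_v/I^rE_v$ embeds into a sum of modules $P_w$, and we are done.

Let $\sV=\CC$ and let $\Omega$ be the space of logarithmic one-forms on $S$. The cohomology is the completion of $(\Omega\otimes E_v)/AE_v$, which is graded by the degree in $E_v$. The degrees $r\leq|v|$ are unchanged in $P_v$. For $r>|v|$ the component of degree $r$ is
\[
\big({\rm Hom}(\CC\omega_0+\CC\omega_1,\Omega)/\hbox{scalars}\big)\otimes(E_v)_{r-1}.
\]
The words $a_1\ldots a_{r-1}$ give functionals that separate the second factor. The letter $a_r$ tests whether $\omega_{a_r}$ is an eigenvector of the first factor. A linear map with the three eigenvectors $\omega_0,\omega_1,\omega_2$ is a scalar.
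\end{proof}

The next lemma is the reason why numerators can be created.

\begin{lem}\label{lemkey}
Let $\sV$ and $\sV'$ be as in Lemma \ref{lemQ}. Let $\Phi:Q(\sV)\to Q(\sV')$ be $\bar U$-linear, and extend it to the completions. If $\Phi[\rho]=0$, then $\Phi[R\rho]=0$ for all $R\in\sO(C)$.
\end{lem}
\begin{proof}
Put $Q'=Q(\sV')$. The complex $\bar\sK(\sV)$ is perfect and has the single cohomology $Q(\sV)$. By Serre duality $\Phi$ is the cup product with a class in $H^1$ of the dual logarithmic complex with coefficients in $Q'$. We represent it by a smooth one-form $\eta$ with values in $\sV^\vee\otimes Q'$ which involves only finitely many elements of $Q'$. Let $t$ be a local coordinate at a point of $\PP^1\setminus S$. In the dual complex the exponents of $\bar t$ are strictly positive. So the $Q'$-valued two-form $\theta=\langle\eta\wedge\rho\rangle$ has an asymptotic expansion in terms
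\begin{equation}\label{expansion}
t^a\bar t^{\,b}\log^j|t|^2\;\frac{dt}{t}\wedge\frac{d\bar t}{\bar t},\qquad a-b\in\ZZ,\quad b>0,
\end{equation}
with $a$ bounded from below. We integrate such forms as principal values. Only the terms with $a=b$ survive the angular integration. Hence the principal values exist, and Stokes' theorem has no boundary terms. Modulo each $I^r$ we may therefore replace $\eta$ by a representative with compact support. With Eq.\ (\ref{sv}) we obtain
\[
\Phi[R\rho]=\int R\,\theta\sL\qquad\hbox{for all }R\in\sO(C).
\]

Let $\sD$ be the space of currents on $C(\CC)$ of type $(1,1)$ or $(1,0)$ which are smooth near the three punctures and have expansions there as in Eq.\ (\ref{expansion}). For type $(1,0)$ we omit $d\bar t/\bar t$. In $\sD$ we also allow terms with $b=0$ and $a\geq1$. Principal values and Stokes' theorem still work. We need two facts on scalar two-forms $\vartheta\in\sD$.

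(a) \emph{If $\int\vartheta=0$, then $\vartheta=\bar\partial\zeta$ with $\zeta\in\sD$.} We solve the equation on $\PP^1$. Near a puncture the expansion can be integrated term by term. The solution differs from this local primitive by a smooth form, whose Taylor terms have $a\geq1$ and $b\geq0$.

(b) \emph{If $\int\vartheta h=0$ for all single-valued polylogarithms $h$, then $\vartheta=0$.} Push $\vartheta h$ forward to $\RR$ along $\log|t|$. Only terms with $a=b>0$ contribute at $0$ and $\infty$, so this distribution decays exponentially. Its moments vanish, hence it is zero. Thus $\chi(|t|)\vartheta$ kills all $h$, for every $\chi\in C_c^\infty(\RR_{>0})$. The map $(\log|t|,\log|1-t|,D)$ is an injective immersion of $C(\CC)$ into $\RR^3$, because $D$ changes sign along the real line with non-zero normal derivative. So the $h$ are dense in $C^\infty(C(\CC))$. Taking $\chi$ to vanish near $1$ we see that $\vartheta$ is supported on the unit circle. As it is smooth near the puncture $1$, it has compact support in $C(\CC)$. By density $\vartheta=0$.

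For $Q'$-valued $\zeta$ we define $\bar\nabla\zeta=\bar\partial\zeta+\zeta\wedge\bar A$. Then $(\bar\nabla\zeta)\sL=\bar\partial(\zeta\sL)$. Subtracting $\bar\nabla\zeta$ from $\theta$ preserves the hypothesis $\int\theta\sL=0$. Suppose that $\theta$ takes values in $Q'I^r$. Choose a complement $T$ of $Q'I^{r+1}$ in $Q'I^r$. Since $\sL\equiv1\bmod I$, the $T$-component of $\theta$ has integral zero. By (a) we can remove it by some $\bar\nabla\zeta$ with $T$-valued $\zeta$. The new $\theta$ takes values in $Q'I^{r+1}$.

After $j$ steps $\theta$ takes values in the free module $Q'I^j$. It has some finite degree $p$ with respect to a basis. From now on we choose homogeneous complements $T$. The steps in degrees $<p$ do not raise the degree beyond $p$. We arrive at a $\theta$ which is homogeneous of degree $p$. The monomials of degree $p$ are free over $\hat U$, so each coefficient $\vartheta$ of $\theta$ satisfies $\int\vartheta\sL=0$. By (b) it vanishes.

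Hence the original $\theta$ equals $\bar\nabla\zeta$, where $\zeta\in\sD$ takes values in a finite dimensional subspace of $Q'$. Suppose that $\zeta$ has terms with $b=0$ at a puncture. Among those with a given $a$ take the highest power of the logarithm, and let $q\in Q'$ be its coefficient. The form $\theta$ has no terms with $b=0$, so $q$ is killed by the residue of $\bar A$. This contradicts Lemma \ref{lemQ} (2). So all terms of $\zeta$ have $b>0$, and $R\zeta\in\sD$. We conclude that $\int R\theta\sL=\int\bar\partial(R\zeta\sL)=0$.
\end{proof}

\begin{prop}\label{propB}
Let $\sV$ be an admissible variation on $S$ and let $\sV'$ be a quotient of its complex local system. Let $\xi\in\fA$ be antihomogeneous and let $v$ be a finite word. Suppose that $\xi[\rho]$ vanishes in $H^1(S,\sV'\otimes P_w)$ for all finite words $w$ that begin with $v$. Then $\xi[R\rho]$ vanishes in $\bH(\sV')$ for all $R\in\sO(C)$.
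\end{prop}
\begin{proof}
By Lemma \ref{lemQ} (3), $\xi[\rho]$ vanishes in $H^1(S,\sV'\otimes\hat E_v)$. We first remove the word $v=a_1\ldots a_N$. Fix $c\in S$. The groups $H^1(S,\{c,t\};\sV)$ form an admissible variation in $t$, which extends across $t=c$. It contains $\sV$, and in it $\rho$ is the derivative of an algebraic section. We repeat this construction $N$ times. With $T_a\beta=-\nabla(\beta/\omega_a)$ we obtain a variation $\sV_+\supset\sV$ and a one-form $\beta$ with values in $\sV_+$ such that
\[
\rho=T_{a_1}\cdots T_{a_N}\beta .
\]
By Eq.\ (\ref{Pw}) the forms $\rho\otimes p_0$ and $\beta\otimes p_N$ are cohomologous. Let $\sV_+'$ be the quotient of $\sV_+$ by the kernel of $\sV\to\sV'$. Then $\xi[\beta]$ lies in the kernel of the map
\[
\bH(\sV_+')\longrightarrow H^1(S,\sV_+'\otimes\hat E_v)
\]
which is induced by $1\mapsto p_N$. This kernel comes from flat sections $\sum_{i<N}h_ip_i$ of $\sV_+'\otimes(E_v/Up_N)$. So $\xi[\beta]=[\gamma]$ in $\bH(\sV_+')$, where $\gamma=h_{N-1}\omega_{a_N}$. Flatness gives $T_{a_1}\cdots T_{a_N}\gamma=0$. We lift $\gamma$ to a form with values in $\sV_+$.

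By the conjugate of Lemma \ref{lempol}, $\xi$ preserves $Q(\sV_+)$. We can therefore apply Lemma \ref{lemkey} to the map $\Phi(x,x')=\xi x-x'$ from $Q(\sV_+\oplus\sV_+)$ to $Q(\sV_+')$. It shows that $\varsigma=(\beta,\gamma)$ has the property $\Phi[R\varsigma]=0$ for all $R$. This property is stable under the operators $T_a$, because
\[
[R\nabla g]=-[g\,dR]-[Rg\,\omega_0]e_0-[Rg\,\omega_1]e_1
\]
and the quotient of any two of the $\omega_a$ lies in $\sO(C)$. Applying $T_{a_1}\cdots T_{a_N}$ we find $\xi[R\rho]=0$ in $\bH(\sV_+')$. This module contains $\bH(\sV')$.
\end{proof}

We combine the two methods.

\begin{thm}\label{thmB}
Assume {\rm(T1)} and {\rm(T2)}. Suppose that $\per_\xi P_{\Gamma_\bw}=0$ for all $\bw$ and all $\xi\in\fJ$. Then there is a dense affine open $X^\circ\subset X$ over $\Qb$ such that
\[
\xi[R\omega]=0\quad\hbox{in }H^d(X^\circ,\CC)
\]
for all $\xi\in\fJ$ and all polynomials $R$ in the functions $t_j^{\pm1}$ and $(1-t_j)^{-1}$.
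\end{thm}
\begin{proof}
We start from Prop.\ \ref{propA} and treat the $2m$ variables one after the other. It suffices to consider antihomogeneous $\xi$. Before we treat $t_j$ we shrink $X^\circ$ such that $t_j$ is a smooth, topologically locally trivial map onto some $S\subset C$. This does not depend on any coefficients. The fibers are affine, so
\[
H^d(X^\circ,P'\otimes t_j^*P)=H^1(S,R^{d-1}t_{j*}P'\otimes P),
\]
where $P'$ is the module in the other variables. If $P'$ is a quotient of $U/I^r$, then $\sV'=R^{d-1}t_{j*}P'$ is a quotient of the admissible variation $\sV=R^{d-1}t_{j*}(U/I^r)$. Regular $d$-forms on $X^\circ$ give one-forms with values in $\sV$. So Prop.\ \ref{propB} applies.

Fix a triangle $\tau$ and the modules of the other triangles. Let $\alpha$ be a form such that $\xi[\alpha]$ vanishes with coefficients $z_\tau^*P_w\otimes y_\tau^*P_w$ for all $w$ that begin with $w_0$. Let $v$ be one of these words. If $w$ begins with $v$, then $P_v$ is a quotient of $P_w$. So $\xi[\alpha]$ vanishes with coefficients $z_\tau^*P_w\otimes y_\tau^*P_v$. By Prop.\ \ref{propB} in the variable $z_\tau$, the class $\xi[R(z_\tau)\alpha]$ vanishes with coefficients $y_\tau^*P_v$. This holds for all $v$ that begin with $w_0$. By Prop.\ \ref{propB} in the variable $y_\tau$, the class $\xi[R(z_\tau)R'(y_\tau)\alpha]$ vanishes with trivial coefficients for $\tau$. We continue with this form and the next triangle.
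\end{proof}

\subsection{Results}

It remains to choose the triangles. Let $\sO\subset\Qb(X)$ be the ring generated over $\Qb$ by all $t_j^{\pm1}$ and $(1-t_j)^{-1}$. It does not depend on the order of the corners.

\begin{prop}\label{propgeo}
Let $Y$ be an irreducible variety of dimension $k$ over $\Qb$. There is a system of triangles that satisfies {\rm(T1)} and {\rm(T2)} and has the following property. The field $\Qb(X)$ has a valuation, composed of $r=d-k$ divisorial valuations, with value group $\ZZ^r$ and residue field $\Qb(Y)$. The values of the units of $\sO$ generate $\ZZ^r$. The residue classes of the elements of $\sO$ of value zero generate the field $\Qb(Y)$.
\end{prop}
\begin{proof}
The variety $Y$ is birational to a component of a hypersurface $g=0$, where $g\in\ZZ[\nu_1,\ldots,\nu_{k+1}]$ is square-free. By the Klein correspondence we identify $\CC^4$ with the set of lines in $\PP^3$ that are skew to a fixed line $\ell_\infty$. Then $d_{ab}=0$ means that the lines $\ell_a$ and $\ell_b$ meet. The group by which we divide is the stabilizer of $\ell_\infty$ in $PGL(4)$.

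\emph{The triangles.} Vertex $2$ owns the triangle $\{0,1,2\}$. Vertex $3$ owns $\{0,1,3\}$ and $\{1,2,3\}$. Every later vertex $j$ has four distinct earlier \emph{references}, grouped in pairs $(a,b)$, $(a',b')$. It owns $\{a,b,j\}$ and $\{a',b',j\}$. We define the references together with a special configuration of lines.

Fix a plane $\Lambda$ and a point $O\notin\Lambda$. Let $\ell_0,\ell_2$ be generic lines through $O$, let $\ell_1,\ell_3$ be generic lines in $\Lambda$, and let $\ell_\infty$ be generic. We add lines of three kinds.
\begin{enumerate}
\item A \emph{free} line is a generic line through $O$ or in $\Lambda$. Its references are $(0,1)$ and $(2,3)$. We take free lines $\ell_4,n_0,n_1,\ldots,n_{k+1}$ in $\Lambda$ and $o,o'$ through $O$.
\item Let $P$ be the intersection of two distinct earlier lines $a,a'\subset\Lambda$. We may add the line $OP$ with references $(a,o)$ and $(a',o')$.
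\item Let $P\neq P'$ be two such points, with $OP$ and $OP'$ already present. There are earlier lines $a,b\subset\Lambda$ with $P\in a\not\ni P'$ and $P'\in b\not\ni P$. We may add the line $PP'$ with references $(a,OP')$ and $(b,OP)$.
\end{enumerate}
Choose affine coordinates in $\Lambda$ with axes $\ell_3$ and $\ell_1$, with $\ell_4$ at infinity, and with $n_0$ passing through $(1,0)$ and $(0,1)$. Define $\nu_j$ by $n_j\cap\ell_1=(0,\nu_j)$.

With (2) and (3) we can join and intersect in $\Lambda$. This gives vertical and horizontal lines and lines of slope $\pm1$ through any known point. The diagonal exchanges the two coordinates. The lines of slope $\mp1$ through $(a,b)$ meet $\ell_3$ in $(a\pm b,0)$. The line through $(0,0)$ and $(1,a)$ meets the vertical line through $(b,0)$ in $(b,ab)$. In all these steps we join two points that are distinct, and intersect two lines that are distinct, for \emph{all} values of $\nu$. In this way we construct the point $P=(g(\nu),0)$ as the intersection of $\ell_3$ with a vertical line.

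The last vertex $p=V-1$ is the line $OP$. We add the three triangles
\begin{equation}\label{extra}
\{0,1,p\},\qquad\{2,3,p\},\qquad\{1,4,p\}.
\end{equation}
This gives $m=2V-2$ distinct triangles. We construct only the lines that are needed. After adding terms $\nu_j-\nu_j$ and a factor $1$ to the calculation, we may assume that every vertex $j$ with $4<j<p$ is a reference of a later vertex.

\emph{Proof of {\rm(T1)}.} In a set $W$ of at least three vertices the two smallest own no triangle inside $W$, the third owns at most one, and every other at most two. With Eq.\ (\ref{extra}) there are at most $2|W|-2$ triangles in $W$. Equality forces $W$ to contain $0,\ldots,4,p$ and the references of all its vertices. Then $W$ contains all vertices, and the triangles are all $m$ triangles.

\emph{Proof of {\rm(T2)}.} We work with real configurations and normalize $d_{01}=1$. Given the earlier points, the shapes determine the distances of $x_j$ to its references. This determines the first five points up to isometry, and leaves at most two choices for each later point. By Eq.\ (\ref{extra}) the point $x_p$ is determined by the first five.

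If (T2) fails, there is an analytic map $x\mapsto x'\neq x$ on an open set of configurations which preserves all shapes and fixes the first five points. The point $x_j'$ depends only on $x_0,\ldots,x_j$. Let $a$ be the last vertex with $x_a'\neq x_a$. Then $4<a<p$, so $a$ lies in a triangle $\{a,b,j\}$ that is owned by a later vertex $j$. We have $x_j'=x_j$. The equality of shapes shows that $(x_j-x_a')^2/(x_j-x_a)^2$ does not depend on $x_j$, which varies in an open set. Hence $x_a'=x_a$, a contradiction.

\emph{The valuation.} Let $\Sigma\subset X_0$ be the closure of the set of special configurations. The following statements hold at its generic point, and also at the generic point of the divisor $g(\nu)=0$. The reason is that $\ell_\infty,\ell_0,\ell_2,o,o'$ and the slopes of $n_1,\ldots,n_{k+1}$ are generic for each fixed $\nu$.

All lines are skew to $\ell_\infty$, and the two lines in each pair of references are skew. The first four points satisfy $d_{02}=d_{13}=0$, while $d_{12},d_{03},d_{23}$ are independent. Their Gram determinant is non-zero, as it contains the term $-d_{23}^2/4$. So their five distances other than $d_{01}$ are local coordinates.

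For each later line the four distances to its references are local coordinates, too. In cases (2) and (3) two references meet the line in one point, and the other two meet it in a second point. The line is not coplanar with either of these intersecting pairs. Hence a first order deformation that keeps the four incidences fixes both points, and it is zero. In case (1) the two incidences cut out transversally the lines in $\Lambda$ or the lines through $O$. These form an affine plane in $\CC^4$ on which the other two distances are affine coordinates.

Every triangle has a side of length zero. If $d_{aj}=0$ and $d_{ab}\neq0$, Eq.\ (\ref{shape}) has the solution $z=0$, $1-y=d_{bj}/d_{ab}$. We have $z\neq y$ for all owned triangles. The same is true for the triangles in Eq.\ (\ref{extra}), because for $g=0$ each of them has exactly one side of non-zero length. So $X\to X_0$ is \'etale at our two points, and $\Sigma$ lifts birationally to $X$. There we may replace the distances by $d$ local coordinates of the form $t_j$ or $1-t_j$. Some of them vanish and cut out $\Sigma$. The others, which we call free, are independent generators of $\Qb(\Sigma)$.

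The vanishing coordinates give the first divisorial valuations. For the triangle $\{0,1,p\}$ we have $1-y=d_{1p}$ on $\Sigma$. This is a M\"obius transform of $g(\nu)$ with a simple zero at $g=0$, where $P$ lies on $\ell_1$. We take the valuation of the component that belongs to $Y$. For $1\leq j\leq k+1$ fix one of the two free coordinates of $n_j$. The other one is then a M\"obius transform of $\nu_j$. Hence the residue field is purely transcendental over $\Qb(Y)$, and it is generated by free coordinates. We let these tend to zero one after the other.

All uniformizers are units of $\sO$. Each $\nu_j$ is a quotient of two polynomials in the free coordinates. After multiplying both by the same unit they have value zero, unless $\nu_j$ vanishes on $Y$. This proves the last claim.
\end{proof}

\begin{thm}\label{main}
Let $Y$ be a smooth projective variety over $\Qb\subset\CC$ and let $M$ be a simple Hodge substructure of $H^*(Y,\QQ)$. Then there are a primitive graph $\Gamma$ and an integer $r$ such that $M(-r)$ is a subquotient of $H_\Gamma^{\min}$.
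\end{thm}
\begin{proof}
If $M$ is Tate, we can take the double edge, whose period is $1$. Let $M$ not be Tate. We show that $\per_\xi P_\Gamma\neq0$ for some $\xi\in\fJ$ and some primitive $\Gamma$.

Replace $Y$ by a connected smooth projective variety over $\Qb$ of minimal dimension $k$ whose cohomology is not $M$-free. By the Lefschetz theorems a twist of $M$ occurs in $H^k(Y)$. Let $Y^\circ\subset Y$ be any dense open subset over $\Qb$. The kernel of $H^k(Y)\to H^k(Y^\circ)$ and the cokernel of $H_c^k(Y^\circ)\to H^k(Y)$ are subquotients of twists of the cohomology of smooth projective varieties of smaller dimension. They are $M$-free. Therefore
\begin{equation}\label{interior}
e_M\neq0\quad\hbox{on the image of}\quad H_c^k(Y^\circ)\to H^k(Y^\circ).
\end{equation}

Take the triangles of Prop.\ \ref{propgeo}. Suppose that $\per_\xi P_{\Gamma_\bw}=0$ for all $\bw$ and all $\xi\in\fJ$. By Thm.\ \ref{thmB}, $e_M[R\omega]=0$ in $H^d(X^\circ)$ for all $R\in\sO$. For sufficiently small $Y^\circ$ the iterated residue along the valuation is a morphism of mixed Hodge structures
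\[
H^d(X^\circ)\longrightarrow H^k(Y^\circ)(k-d).
\]
After multiplying $\omega$ by a unit of $\sO$ we may assume that it has a simple pole at each stage. Its iterated residue is then a rational $k$-form $\beta\neq0$ on $Y$. If $R\in\sO$ has value $\geq0$ and residue class $\bar R$, the residue of $R\omega$ is $\bar R\beta$. The classes $\bar R$ form a ring. It contains a finitely generated $\Qb$-algebra $\mathcal B$ with fraction field $\Qb(Y)$. So $e_M$ kills the classes of all forms in $\mathcal B\beta$.

Choose a finite map $\pi:{\rm Spec}\,\mathcal B\to\A^k$. We shrink $Y^\circ$ to $\pi^{-1}(h\neq0)$ for a polynomial $h\neq0$, such that $\pi$ is \'etale on $Y^\circ$ and $\beta$ has neither zeros nor poles there. The top forms on $Y^\circ$ are a right module over the differential operators on $\A^k$, and vector fields map them to exact forms. Hence $\mathcal B\beta$ spans the same subspace of $H^k(Y^\circ)$ as the submodule that it generates. This submodule is everything where $h\neq0$. So it contains the minimal extension of the connection $\pi_*\Omega^k_{Y^\circ}$. The map $H_c^k(Y^\circ)\to H^k(Y^\circ)$ factors through the de Rham cohomology of the minimal extension. Thus $e_M$ vanishes on its image, in contradiction to Eq.\ (\ref{interior}).
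\end{proof}

Grothendieck's period conjecture states that formal periods are determined by their numerical values \cite{KZ}, \cite{HM}. It turns the theorem into a statement on numbers.

\begin{cor}\label{cormain}
Assume the period conjecture, and let $M$ be as in Thm.\ \ref{main} and not Tate. Then there is a primitive graph whose period is not a $\Qb$-linear combination of periods of motives over $\Qb$ with $M$-free Hodge realization.
\end{cor}
\begin{proof}
For $\xi\in\fJ$ the functional $\per_\xi$ is defined on formal periods. It vanishes on those of $M$-free motives. In the proof of Thm.\ \ref{main} we found $\Gamma$ and $\xi\in\fJ$ with $\per_\xi P_\Gamma\neq0$.
\end{proof}

For example, take finitely many varieties and close the class of their motives under tensor products, duals, subquotients and extensions. The semisimple Hodge realizations in this class are representations of one algebraic group. They miss $H^1$ of some elliptic curve with complex multiplication. Under the period conjecture, some $P_\Gamma$ is not a period of this class.

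\section{Outlook: $\phi^4$-Theory}\label{outlook}

We have not proved Thm.\ \ref{main} for graphs with vertices of degree at most four. High degrees enter in two places.

First, (T2) needs about two triangles per vertex, so that the shapes determine the configuration. In $\phi^4$-theory there is not enough room for so many sequential graphs. The map to the shapes then has fibers of positive dimension, and Step 5 of Prop.\ \ref{propA} only shows that certain fiber integrals vanish.

Second, Lemma \ref{lemQ} (3) uses all three letters at every position of a word. A repeated letter raises the degree of a corner. The sequential graphs that fit into primitive $\phi^4$-graphs, like the zig-zag strips, have no repeated letters.

The $c_2$-invariants of $\phi^4$-graphs appear to be very restricted \cite{BS2}, \cite{PS}. Our proof suggests some caution in carrying this observation over to periods: the variety $Y$ enters through residues of the multiples $R\omega$, and our argument makes no use of the $c_2$-invariant. Whether the restrictions in $\phi^4$-theory extend from the $c_2$-invariant to all of $H_\Gamma^{\min}$ is an open question.

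\begin{thebibliography}{99}
\bibitem{AND} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992), 1--24.
\bibitem{BB} P. Belkale, P. Brosnan, \emph{Matroids, motives, and a conjecture of Kontsevich}, Duke Math. J. 116 (2003), 147--188.
\bibitem{BB2} P. Belkale, P. Brosnan, \emph{Periods and Igusa local zeta functions}, Int. Math. Res. Not. (2003), 2655--2670.
\bibitem{BEK} S. Bloch, H. Esnault, D. Kreimer, \emph{On motives associated to graph polynomials}, Comm. Math. Phys. 267 (2006), 181--225.
\bibitem{BK} D. Broadhurst, D. Kreimer, \emph{Knots and numbers in $\phi^4$ theory to 7 loops and beyond}, Int. J. Mod. Phys. C 6 (1995), 519--524.
\bibitem{BSV} F. Brown, \emph{Polylogarithmes multiples uniformes en une variable}, C. R. Math. Acad. Sci. Paris 338 (2004), 527--532.
\bibitem{BCG} F. Brown, \emph{Feynman amplitudes, coaction principle, and cosmic Galois group}, Commun. Number Theory Phys. 11 (2017), 453--556.
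\bibitem{BN} F. Brown, \emph{Notes on motivic periods}, Commun. Number Theory Phys. 11 (2017), 557--655.
\bibitem{BD} F. Brown, D. Doryn, \emph{Framings for graph hypersurfaces}, arXiv:1301.3056.
\bibitem{BDU} F. Brown, C. Dupont, \emph{Single-valued integration and double copy}, J. Reine Angew. Math. 775 (2021), 145--196.
\bibitem{BS} F. Brown, O. Schnetz, \emph{A K3 in $\phi^4$}, Duke Math. J. 161 (2012), 1817--1862.
\bibitem{BS2} F. Brown, O. Schnetz, \emph{Modular forms in quantum field theory}, Commun. Number Theory Phys. 7 (2013), 293--325.
\bibitem{COHN} P. M. Cohn, \emph{Free rings and their relations}, 2nd ed., Academic Press, 1985.
\bibitem{DE} M. D'Addezio, H. Esnault, \emph{On the universal extensions in Tannakian categories}, Int. Math. Res. Not. (2022), 14008--14033.
\bibitem{DEL} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
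\bibitem{DOR} D. Doryn, \emph{On one example and one counterexample in counting rational points on graph hypersurfaces}, Lett. Math. Phys. 97 (2011), 303--315.
\bibitem{HZ} R. Hain, S. Zucker, \emph{Unipotent variations of mixed Hodge structure}, Invent. Math. 88 (1987), 83--124.
\bibitem{HM} A. Huber, S. M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.
\bibitem{KZ} M. Kontsevich, D. Zagier, \emph{Periods}, in: Mathematics unlimited---2001 and beyond, Springer, 2001, 771--808.
\bibitem{PS} E. Panzer, O. Schnetz, \emph{The Galois coaction on $\phi^4$ periods}, Commun. Number Theory Phys. 11 (2017), 657--705.
\bibitem{SAI} M. Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990), 221--333.
\bibitem{FQ} O. Schnetz, \emph{Quantum field theory over $\FF_q$}, Electron. J. Combin. 18 (2011), P102.
\bibitem{GF} O. Schnetz, \emph{Graphical functions and single-valued multiple polylogarithms}, Commun. Number Theory Phys. 8 (2014), 589--675.
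\bibitem{STEM} J. Stembridge, \emph{Counting points on varieties over finite fields related to a conjecture of Kontsevich}, Ann. Comb. 2 (1998), 365--385.
\end{thebibliography}

\end{document}
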